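\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\sh}{\operatorname{sh}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\begin{document}

\title{Hyperfiniteness of Free Actions of Solvable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves that every free Borel action of a countable solvable group generates a hyperfinite equivalence relation. Nothing is assumed about the derived length, the ranks of the abelian factors, or the number of generators, and the proof covers all countable hyperabelian groups. The method is to replace the word metric on the orbits of a normal subgroup by a coarser, locally finite structure which has bounded dimension and is invariant under the whole group. An extension theorem carries such structures across one abelian factor. We also show that these actions have asymptotic separation index at most $1$. For example, if a finitely generated solvable group $\Gamma$ has a bipartite Cayley graph, then the Schreier graph on $F(2^\Gamma)$ has a Borel proper $3$-coloring.
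\end{abstract}

\maketitle

\section*{Introduction}

A central aim of invariant descriptive set theory is to understand the orbit equivalence relations of Borel actions of countable groups. The simplest nontrivial ones are \emph{hyperfinite}, meaning that they are increasing unions of Borel equivalence relations with finite classes. Ornstein and Weiss \cite{OW} showed that an action of an amenable group is hyperfinite off a null set, and Weiss \cite{W} asked whether the null set can be dispensed with. The starting point of this paper is the memoir of Gao, Jackson, Krohne and Seward \cite{GJKS}. They describe a program which moves from abelian to nilpotent to solvable to amenable groups, and which asks at each stage what marker structures the actions carry. We carry out the solvable stage of the hyperfiniteness problem for free actions.

We recall what was known. The case of $\Z$ is due to Weiss \cite{W} and Slaman--Steel \cite{SlSt}, and that of $\Z^n$ to Weiss. Jackson, Kechris and Louveau \cite{JKL} treated groups of polynomial growth. Gao and Jackson \cite{GJ} invented orthogonal markers to handle all countable abelian groups, and Schneider and Seward \cite{SS} extended their method to locally nilpotent groups. Conley, Jackson, Marks, Seward and Tucker-Drob \cite{CJMST} introduced Borel asymptotic dimension. They settled the problem for polycyclic groups, and for free actions of a class of solvable groups which includes $\Z_2\wr\Z$ and the solvable groups of finite Pr\"ufer rank. All of these groups are increasing unions of groups of finite asymptotic dimension. Greb\'ik, Marks, Rozho\v{n} and Shinko \cite{GMRS} have since allowed the dimension to grow slowly with the scale. For arbitrary amenable groups, Elek and Tim\'ar \cite{ET}, building on Glasner and Liu \cite{GL}, constructed Borel F{\o}lner tilings, but these do not form an increasing sequence.

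A group is \emph{hyperabelian} if it has an ascending, possibly transfinite, series of normal subgroups with abelian factors. Solvable groups are those for which the series can be taken finite.

\begin{mainthm}
Let $\Gamma$ be a countable solvable group, or more generally a countable hyperabelian group, and let $\Gamma\curvearrowright X$ be a free Borel action on a standard Borel space. Then:
\begin{enumerate}
\item the orbit equivalence relation is hyperfinite;
\item for every finite $S\subseteq\Gamma$ there is a Borel partition $X=U_0\sqcup U_1$ such that the graph with edges $\{x,s\cdot x\}$, $s\in S$, has finite components on each $U_i$.
\end{enumerate}
\end{mainthm}

In the language of \cite{CJMST}, (2) says that the asymptotic separation index is at most $1$. The theorem applies, for instance, to the free solvable groups of every derived length and to all iterated wreath products $\Z\wr(\Z\wr(\cdots\wr\Z))$. Freeness can be weakened to the assumption that only countably many stabilizers occur. We do not treat general non-free actions, and Weiss's question for arbitrary amenable groups remains open.

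We explain the idea. A direct induction on the derived length runs into the fact that the dimension of an abelian factor, measured at the scale needed for the factors above it, can be far larger than that scale. We therefore change the geometry after each factor. Given a normal subgroup $N$, we construct a sequence of partitions of the $N$-orbits into finite cells. Infinitely often, every point lies deep inside its cell, and so do its translates in all nearby $N$-orbits. The depths define a tree-like metric on the $N$-orbits. Its balls are finite, though not of bounded size. It has bounded dimension, and each element of $\Gamma$ changes it by at most an additive constant. The next abelian factor is then handled as though everything below it had bounded dimension.

Several ingredients come from earlier work. Modifying boundaries at successively smaller scales to keep them in general position is the orthogonal marker method of \cite{GJ}. The use of a dimension bound which is known before the scale is chosen follows the union theorem of \cite{CJMST}. Our partitions use a priority rule of the kind in \cite{CKR}. Lemma~\ref{lem:nest} is a relative of the toast constructions, which originate with B.~Miller (see \cite{CM,GJKS,GJKSb}). Symmetry is broken with the color reduction of Cole and Vishkin \cite{CV}.

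The paper has three sections. In \S\ref{sec:basic} we define \emph{good coarse structures}, which are what the induction carries, and prove their basic properties. In \S\ref{sec:ext} we state and prove the Extension Theorem. Its first half (\S\ref{ss:scales}, \S\ref{ss:select}) depends on \S\ref{ss:regions}, and its second half (\S\ref{ss:D}, \S\ref{ss:M}) depends on the first half and on \S\ref{ss:nest}. In \S\ref{sec:app} we deduce the Main Theorem and some corollaries.

\section{Basic Definitions and Results}\label{sec:basic}

\subsection{Coarse structures}

Throughout, $\Gamma$ is a countable group with a free Borel action on a standard Borel space $X$. For $H\le\Gamma$, the orbit equivalence relation of $H$ is $E_H$. We fix a Borel linear order on $X$, to which the words ``least'' and ``$\min$'' refer.

List a generating set of $\Gamma$ as $g_1,g_2,\dots$, and give $g_i^{\pm1}$ weight $i$. Let $W(\ell)$ be the set of products of total weight at most $\ell$. These sets are symmetric, contain $1$ and exhaust $\Gamma$. They satisfy $W(\ell)W(\ell')\subseteq W(\ell+\ell')$ and $|W(\ell)|\le3^\ell$. A function is \emph{elementary} if it is bounded by a fixed iterate of $t\mapsto2^t$. As usual, $\log^*K$ is the number of times $\log_2$ must be applied to $K$ to reach a value at most $1$.

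For $V\subseteq X^2$ and $Y\subseteq X$, put $V(Y)=\{y:\exists x\in Y\ (x,y)\in V\}$ and $V(x)=V(\{x\})$. Relations are composed by $(UV)(x)=U(V(x))$, and $V^n$ is the $n$-fold composition. We identify a map with its graph, and a set $S\subseteq\Gamma$ with the relation $\{(x,s\cdot x):s\in S,\ x\in X\}$. We call $V$ \emph{locally finite} if all $V(x)$ and $V^{-1}(x)$ are finite. The \emph{$V$-components} of $Y$ are the components of the graph which $V\cup V^{-1}$ induces on $Y$. Everything constructed below is Borel by the Lusin--Novikov theorem, and we will not repeat this.

\begin{defn}
Let $N$ be a normal subgroup of $\Gamma$. A \emph{coarse structure for $N$} is a family $\CG$ of locally finite Borel subsets of $E_N$ such that:
\begin{enumerate}
\item $\CG$ is closed under Borel subsets, finite unions, inverses and compositions;
\item $\CG$ contains every $n\in N$, and $gGg^{-1}\in\CG$ for all $G\in\CG$ and $g\in\Gamma$;
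\item there are symmetric $G_1\subseteq G_2\subseteq\cdots$ in $\CG$ such that every member of $\CG$ is contained in some $G_k$.
\end{enumerate}
A Borel relation is \emph{controlled} if it is contained in $SG$ for some finite $S\subseteq\Gamma$ and some $G\in\CG$. The \emph{shadow} of a pair $(x,g\cdot x)$ is $gN\in\Gamma/N$. We write $\sh(V)$ for the set of shadows of the pairs in $V$.
\end{defn}

Shadows are well defined because the action is free, and $\sh(UV)\subseteq\sh(U)\sh(V)$. Controlled relations are locally finite, have finite shadows, and are closed under the operations in (1). A controlled subset of $E_N$ belongs to $\CG$.

\begin{defn}
A coarse structure $\CG$ for $N$ is \emph{good} if it has the following dimension and marker properties.
\begin{enumerate}
\item[(D)] For every $G\in\CG$ there is a map $\sigma\colon X\to X$ belonging to $\CG$ which takes at most $4$ values on each set $G(x)$.
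\item[(M)] Let $D\subseteq\Gamma$ be a finite symmetric set containing $1$ whose elements commute modulo $N$. Let $V$ be controlled, with $\sh(V)\subseteq DN/N$. Then there are Borel sets $M_0,M_1$ such that $D\cdot(M_0\cup M_1)=X$ and $V\cap(M_i\times M_i)\subseteq E_N$ for $i=0,1$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:limit}
The trivial subgroup has a good coarse structure. If $(N_\beta)$ is a countable increasing chain of normal subgroups with an increasing chain of good coarse structures $(\CG_\beta)$, then $\bigcup\CG_\beta$ is a good coarse structure for $N=\bigcup N_\beta$.
\end{lem}

\begin{proof}
For the trivial subgroup take the Borel subsets of the diagonal. Property (D) is clear. For (M), let $M_1=\varnothing$, and let $M_0$ be a Borel maximal independent set for the graph $D\setminus\{1\}$, which exists by \cite{KST}.

For the union, only (M) needs comment. The given $V$ is controlled for some $\CG_\beta$. Its shadow modulo $N_\beta$ consists of finitely many cosets $sN_\beta$ with $s\in DN$. Increase $\beta$ until these $s$ lie in $DN_\beta$ and the elements of $D$ commute modulo $N_\beta$. Then apply (M) for $\CG_\beta$.
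\end{proof}

\subsection{Colorings and marker regions}\label{ss:regions}

Fix a good coarse structure $\CG$ for $N$. The point of the next two lemmas is that their numerical bounds depend only on shadows.

\begin{lem}\label{lem:color}
If $V$ is controlled, there is a Borel coloring $c$ of $X$ with at most $6^{|\sh(V)|}$ colors such that $c(x)\ne c(y)$ for all $(x,y)\in V\setminus E_N$.
\end{lem}

\begin{proof}
By taking a product of colorings, we may assume that $\sh(V)=\{sN\}$ with $s\notin N$. Apply (M) to $D=\{1,s,s^{-1}\}$ and the relation $\bigcup_{g\in D}g^{-1}Vg$, whose shadow is also $\{sN\}$. The six sets $g\cdot M_i$ cover $X$, and none of them contains a $V$-related pair.
\end{proof}

For a finite subset $F$ of an abelian group, written additively, define the \emph{box}
\[
Q_F(\lambda)=\Big\{\sum_{f\in F}a_ff:\ a_f\in\Z,\ |a_f|\le\lambda\Big\}.
\]
Boxes are symmetric, and $Q_F(\lambda)+Q_F(\lambda')=Q_F(\lambda+\lambda')$. The box $Q_F((2m+1)\lambda)$ is covered by the translates of $Q_F(\lambda)$ by the elements $\lambda\sum a_ff$ with all $a_f$ even and $|a_f|\le2m$. There are at most $(2m+1)^{|F|}$ of these.

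\begin{lem}\label{lem:regions}
Let $F$ be a finite set of commuting elements of $\Gamma/N$, and let $V$ be controlled with $\sh(V)\subseteq Q_F(\lambda)$. Then there is a controlled map $\sigma\colon X\to X$ with $\sh(\sigma)\subseteq Q_F(2\lambda)$ which takes at most $8\cdot3^{|F|}$ values on each set $V(x)$.
\end{lem}

\begin{proof}
Let $D\ni1$ be a finite symmetric subset of $\Gamma$ with image $Q_F(2\lambda)$. Let $V'$ consist of the pairs in $DVV^{-1}D$ whose shadow is in $Q_F(2\lambda)$. Apply (M) to $D$ and $V'$, and put $\mu(y)=\min\big(D\cdot y\cap(M_0\cup M_1)\big)$. Apply (D) to $G=V'\cap E_N$ to get $\sigma_0$, and put $\sigma=\sigma_0\mu$.

Fix $x$. For $z\in\mu(V(x))$, the shadow of $(x,z)$ lies in $Q_F(3\lambda)$. Sort these points $z$ into at most $2\cdot3^{|F|}$ groups, according to a set $M_i$ containing $z$ and a translate of $Q_F(\lambda)$ containing the shadow. Two points of one group are $V'$-related, so they are $G$-related by (M). Hence $\sigma_0$ takes at most $4$ values on each group.
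\end{proof}

\subsection{Nested partitions}\label{ss:nest}

\begin{lem}\label{lem:nest}
Let $V$ be a symmetric relation on a set $Y\subseteq X$, and let $j\ge1$. Suppose that finite-to-one maps $\theta_k\colon Y\to X$ and functions $f_k\colon Y\to[0,\infty)$ are given for all $k\ge k_0$, and that:
\begin{enumerate}
\item if $\theta_k(x)=\theta_k(y)$, then $\theta_{k'}(x)=\theta_{k'}(y)$ and $f_{k'}(x)=f_{k'}(y)$ for all $k'>k$;
\item if $(x,y)\in V$, then $|f_k(x)-f_k(y)|\le j$, and $f_k(x)>j$ implies $\theta_k(x)=\theta_k(y)$;
\item $\sup_kf_k(x)=\infty$ for every $x\in Y$.
\end{enumerate}
Let $\kappa(x)$ be the least $k$ with $f_k(x)\ge2j+1$. Then the map $\eta(x)=(\kappa(x),\theta_{\kappa(x)}(x))$ is finite-to-one and takes at most two values on each set $V(x)$.
\end{lem}

\begin{proof}
The first assertion is clear. Fix $x$, let $k_1$ be least with $f_{k_1}(x)>j$, and let $k_2>k_1$ be least with $f_{k_2}(x)\ge2j+1$. Let $y\in V(x)$. For $k<k_1$ we have $f_k(y)\le2j$. For $k\ge k_1$ we have $\theta_k(y)=\theta_k(x)$, and for $k>k_1$ also $f_k(y)=f_k(x)$. So $\eta(y)$ is $(k_1,\theta_{k_1}(x))$ or $(k_2,\theta_{k_2}(x))$.
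\end{proof}

\section{The Extension Theorem}\label{sec:ext}

\subsection{Statement of the extension theorem}

\begin{thm}[Extension Theorem]\label{thm:ext}
Let $N\le N'$ be normal subgroups of $\Gamma$ with $A=N'/N$ abelian. Every good coarse structure $\CG$ for $N$ is contained in a good coarse structure $\CG'$ for $N'$.
\end{thm}

The proof occupies the rest of this section. Fix $N$, $N'$, $\CG$, and a cofinal sequence $(G_k)$ of symmetric members of $\CG$. Until the end of \S\ref{ss:select}, the words ``controlled'' and ``shadow'' refer to $\CG$ and $N$.

\subsection{Choice of the scales}\label{ss:scales}

Let $\overline W(\ell)$ be the image of $W(\ell)$ in $\Gamma/N$. Put
\[
Q_\ell(\lambda)=Q_{A\cap\overline W(\ell)}(\lambda),\qquad \Sigma(\ell,\lambda)=Q_\ell(\lambda)\,\overline W(\ell).
\]
Conjugation by an element of $\overline W(\ell')$ maps $Q_\ell(\lambda)$ into $Q_{\ell+2\ell'}(\lambda)$. Therefore
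\begin{equation}\label{eq:sigma}
\begin{gathered}
\Sigma(\ell,\lambda)^{-1}\subseteq\Sigma(3\ell,\lambda),\qquad \Sigma(\ell,\lambda)^n\subseteq\Sigma(2n\ell,n\lambda),\\
\Sigma(\ell,\lambda)\cap A\subseteq Q_\ell(\lambda+1).
\end{gathered}
\end{equation}
Define absolute constants by $w_1=20$, $w_{k+1}=2^{w_k}$, and
\[
\ell_k=8kw_k,\quad m_k=8\cdot3^{3^{\ell_k}},\quad a_k=3^{2kw_k}m_k,\quad b_k=a_{k+1}+1,\quad s_k=48b_k.
\]
Write $W_k=W(w_k)$. Also put $\lambda_1=1$, $r_k=5ks_k\lambda_k$ and $\lambda_{k+1}=14r_k$.

We recursively define symmetric, reflexive, controlled relations $B_k$ with $\sh(B_k)\subseteq\Sigma(w_k,\lambda_k)$. Let $B_1=W_1\cup G_1$. Given $B_k$, put
\[
C_k=B_k^k,\qquad P_k=C_k^4\cap E_{N'}.
\]
By \eqref{eq:sigma}, $\sh(P_k)\subseteq Q_{\ell_k}(5k\lambda_k)$, so $\sh(P_k^{s_k})\subseteq Q_{\ell_k}(r_k)$. Lemma~\ref{lem:regions} gives a controlled map $\sigma_k$ such that
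\begin{equation}\label{eq:mult}
|\sigma_k(P_k^{s_k}(x))|\le m_k\quad\text{for all }x,
\end{equation}
and such that $T_k=\sigma_kP_k^{s_k}$ has shadow in $Q_{\ell_k}(3r_k)$. In particular, $T_k\subseteq E_{N'}$. Let $B_{k+1}$ be the least symmetric relation with
\begin{equation}\label{eq:B}
W_{k+1}\ \cup\ G_{k+1}\ \cup\ T_kB_k^2\ \cup\ C_kT_k^{-1}T_kP_k^{s_k}\ \subseteq\ B_{k+1}.
\end{equation}
The last term contains $B_k$. The last two terms have shadows in $\Sigma(\ell_k,7r_k)^2$. By \eqref{eq:sigma}, they and their inverses have shadows in $\Sigma(12\ell_k,14r_k)$. Since $12\ell_k\le w_{k+1}$, we get $\sh(B_{k+1})\subseteq\Sigma(w_{k+1},\lambda_{k+1})$, and the recursion continues.

Finally, apply Lemma~\ref{lem:color} to $T_kW_kT_k^{-1}$, obtaining a coloring $c_k$ with $K_k$ colors. The shadow of this relation has at most $(6r_k+1)^{2\cdot3^{\ell_k}}3^{w_k}$ elements, and $r_k\le(70ks_k)^k$. So $K_k$ is bounded by an elementary function of $w_{k+1}$. Hence there is an absolute constant $c$ with
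\begin{equation}\label{eq:logstar}
\log^*K_k\le k+c.
\end{equation}

\subsection{Construction of the selectors}\label{ss:select}

We call a map $\pi\colon X\to X$ \emph{regular} on a set $Y$ if $\pi(y)=\pi(y')$ whenever $y,y'\in Y$ lie in the same $N'$-orbit.

\begin{prop}\label{prop:select}
There are Borel maps $\pi_k\colon X\to X$ with $\pi_k\subseteq T_k$ such that, for every $x$, there are infinitely many $k$ for which $\pi_k$ is regular on $C_k(x)$.
\end{prop}

\begin{proof}
The construction has rounds $n=1,2,\dots$. Round $n$ starts from the boundary of a partition at level $n$. At each lower level it replaces its current boundary by the boundary of a surrounding layer of smaller cells. We arrange that only boundedly many rounds are present near any point at a given level. The map $\pi_k$ then follows the latest round which is present.

Let $\rho_k$ be the path metric of the graph $P_k$, with value $\infty$ between different components. In round $n$ we make the following definitions for $k=n,n-1,\dots,1$ in turn. First,
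\[
t_{k,n}=12\sum_{k\le n'<n}\varphi_{k,n'},\qquad
\pi_{k,n}(y)=\min\{\sigma_k(z):\rho_k(y,z)\le t_{k,n}(y)\}.
\]
Next, $U_{n,n}=X$. For $k<n$, the set $U_{k,n}$ is the union of those fibers of $\pi_{k,n}$ which meet $C_kC_{k+1}(Y_{k+1,n})$. Finally,
\begin{align*}
Y_{k,n}&=\{y:\exists y'\in P_k(y)\ [\pi_{k,n}(y)\ne\pi_{k,n}(y')\text{ and }\{y,y'\}\cap U_{k,n}\ne\varnothing]\},\\
\varphi_{k,n}(y)&=\max\{0,\ 1-\rho_k(y,U_{k,n})/s_k\}.
\end{align*}
We show by induction that, after each round, the objects defined so far satisfy:
\begin{enumerate}
\item[(i)] $\pi_{k,n}\subseteq T_k$, and $t_{k,n}$ is bounded by $12b_k$ and is $\frac12$-Lipschitz for $\rho_k$;
\item[(ii)] for all $k$ and $y$, there are at most $a_k$ rounds $n$ for which $Y_{k,n}$ meets $C_k^2(y)$;
\item[(iii)] for all $k$ and $y$, there are at most $b_k$ rounds $n$ with $\varphi_{k,n}(y)>0$.
\end{enumerate}

For (i), use (iii) for the earlier rounds. It gives $t_{k,n}\le12b_k\le s_k$, so $\pi_{k,n}\subseteq T_k$. Across an edge of $P_k$, at most $2b_k$ of the functions $\varphi_{k,n'}$ change, each by at most $1/s_k$. So $t_{k,n}$ changes by at most $24b_k/s_k=\frac12$.

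For (ii), note that the image of $\sh(B_k)$ in $\Gamma/N'$ lies in that of $W_k$. Hence $C_k^2(y)$ meets at most $3^{2kw_k}$ orbits of $N'$. Two of its points in the same $N'$-orbit are $P_k$-related. So it suffices to show that for each $z$ the set
\[
R=\{n:Y_{k,n}\cap P_k(z)\ne\varnothing\}
\]
has at most $m_k$ elements. For real $t$, let $Z(t)=\{\sigma_k(y):\rho_k(z,y)\le t\}$. Let $n\in R$ and $t=t_{k,n}(z)$. By (i), for each $y\in P_k^2(z)$ the set whose minimum is $\pi_{k,n}(y)$ lies between $Z(t-3)$ and $Z(t+3)$. Since $\pi_{k,n}$ is not constant on $P_k^2(z)$, we have $Z(t-3)\subsetneq Z(t+3)$. Moreover $\rho_k(z,U_{k,n})\le2$, so $\varphi_{k,n}(z)\ge\frac12$. It follows that $t_{k,n'}(z)\ge t+6$ for all $n'>n$. Thus the elements of $R$ account for separate increases of $Z$. By \eqref{eq:mult}, $|R|\le|Z(12b_k+3)|\le m_k$.

For (iii), suppose $n>k$ and $\varphi_{k,n}(y)>0$. Then
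\[
y\in P_k^{s_k}(U_{k,n})\subseteq P_k^{s_k}T_k^{-1}T_kC_kC_{k+1}(Y_{k+1,n}).
\]
By \eqref{eq:B}, the set $Y_{k+1,n}$ meets $C_{k+1}B_{k+1}(y)\subseteq C_{k+1}^2(y)$. By (ii) there are at most $a_{k+1}$ such $n$. Allowing for $n=k$ gives the bound $b_k$. This completes the induction.

Each $y$ lies in $U_{k,k}=X$, and by (iii) it lies in only finitely many of the sets $U_{k,n}$ for a given $k$. Put $\pi_k(y)=\pi_{k,n}(y)$, where $n$ is largest with $y\in U_{k,n}$.

Suppose that $\pi_k$ is not regular on $C_k(x)$, as witnessed by $y,y'$. Then $(y,y')\in P_k$. Let $n$ be largest such that $U_{k,n}$ contains $y$ or $y'$. If it contains both, then $\pi_{k,n}$ agrees with $\pi_k$ at both points. If it contains only one, then they lie in different fibers of $\pi_{k,n}$. In either case $y\in Y_{k,n}$. Thus there is a largest $n_k\ge k$ such that $Y_{k,n_k}$ meets $C_k(x)$, by (ii), and $n_k\ge n$.

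If $\pi_{k+1}$ also fails to be regular on $C_{k+1}(x)$, then $x\in C_{k+1}(Y_{k+1,n_{k+1}})$. Hence $C_k(x)\subseteq U_{k,n_{k+1}}$, and so $n_k\ge n\ge n_{k+1}$. If regularity failed for all $k\ge k_0$, we would therefore have $n_{k_0}\ge n_k\ge k$ for all such $k$, which is absurd.
\end{proof}

\subsection{The new structure and the dimension property}\label{ss:D}

Define the \emph{depth} $d_k(x)$ to be the largest $i\in\{0,\dots,k\}$ such that $\pi_k$ is regular on $B_k^i(x)$. It changes by at most $1$ across a pair in $B_k$. By Proposition~\ref{prop:select}, every $x$ has $d_k(x)=k$ for infinitely many $k$. Put
\[
p_k^i(x)=\big(\pi_k(g\cdot x)\big)_{g\in W_k^i},\qquad
\tau_k(x)=\big(p_k^0(x),\dots,p_k^{d_k(x)-1}(x)\big).
\]
Thus $\tau_k(x)$ is a word of length $d_k(x)$, and $p_k^0(x)=\pi_k(x)$.

For words $u,v$, let $\Delta(u,v)$ be the least $j$ such that $u$ and $v$ become equal after deleting at most $j$ final letters from each. This is a metric. Put
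\[
\delta_k(x,y)=\Delta(\tau_k(x),\tau_k(y)),\qquad \delta(x,y)=\sup_k\delta_k(x,y).
\]
We have $\delta_k\le k$. Explicitly, $\delta_k(x,y)\le j$ means that $|d_k(x)-d_k(y)|\le j$ and that $p_k^i(x)=p_k^i(y)$ for all $i<\max\{d_k(x),d_k(y)\}-j$.

\begin{lem}\label{lem:delta}
\begin{enumerate}
\item If $(x,y)\in B_k^j\cap E_{N'}$, then $\delta_k(x,y)\le j$.
\item If $g\in W_k$, then $\delta_k(g\cdot x,g\cdot y)\le\delta_k(x,y)+2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The depths differ by at most $j$. Assume $d_k(x)\ge d_k(y)$, and let $i<d_k(x)-j$ and $g\in W_k^i$. The points $g\cdot x$ and $g\cdot y$ lie in $B_k^{i+j}(x)$, and they lie in one $N'$-orbit since $N'$ is normal. So $\pi_k$ agrees on them.

(2) Applying $g$ changes each depth by at most $1$, and $p_k^i(g\cdot x)$ is determined by $p_k^{i+1}(x)$.
\end{proof}

Let $\CG'$ be the family of Borel subsets of $E_{N'}$ on which $\delta$ is bounded.

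\begin{lem}\label{lem:D}
$\CG'$ is a coarse structure for $N'$. It contains $\CG$ and has property {\rm(D)}.
\end{lem}

\begin{proof}
Given $x$ and $j$, choose $k$ with $d_k(x)>j$. Then $\delta(x,y)\le j$ implies $\pi_k(y)=\pi_k(x)$, and $\pi_k$ is finite-to-one. So the members of $\CG'$ are locally finite. By Lemma~\ref{lem:delta}(1) and the bounds $\delta_i\le i$, we have $\delta\le k$ on $B_k\cap E_{N'}$. Hence $\CG'$ contains $\CG$ and all elements of $N'$. Similarly, $\delta(g\cdot x,g\cdot y)\le\max\{k,\delta(x,y)+2\}$ for $g\in W_k$, which gives invariance under conjugation. The other axioms hold because $\delta$ is a pseudometric on each $N'$-orbit.

We prove (D) for $G=\{(x,y)\in E_{N'}:\delta(x,y)\le r\}$, where $r$ is a positive integer. Let $\theta_0$ be the identity and $\theta_k=\pi_k\theta_{k-1}$. By \eqref{eq:B} and induction,
\begin{equation}\label{eq:theta}
\theta_{k-1}\subseteq B_k\cap E_{N'}.
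\end{equation}
Put $\tau'_k(x)=\tau_k(\theta_{k-1}(x))$, and let $f_k(x)$ be the length of this word. If the word is nonempty, its first letter is $\theta_k(x)$. By Lemma~\ref{lem:delta}(1), $\Delta(\tau_k(x),\tau'_k(x))\le1$. So for $(x,y)\in G$ we have $\Delta(\tau'_k(x),\tau'_k(y))\le j$, where $j=r+2$. The hypotheses of Lemma~\ref{lem:nest} follow. Let $\kappa$ and $\eta$ be as in that lemma, and put $J=2j+1$.

Label each $x$ by $\eta(x)$ together with the prefix of $\tau'_k(x)$ of length $J(\lfloor f_k(x)/J\rfloor-1)$, where $k=\kappa(x)$. Among the points $y\in G(x)$ with a given value $\kappa(y)=k$, this length takes at most two values, because $|f_k(y)-f_k(x)|\le j$. Each such prefix omits at least $j$ letters of $\tau'_k(y)$, so it is also a prefix of $\tau'_k(x)$. Hence at most four labels occur on $G(x)$.

If $x$ and $y$ have the same label, then they lie in one $N'$-orbit. Moreover, $\Delta(\tau'_k(x),\tau'_k(y))$ is less than $J$ for $k<\kappa(x)$, less than $2J$ for $k=\kappa(x)$, and $0$ for $k>\kappa(x)$. So $\delta(x,y)\le2J+2$. The map sending $x$ to the least point with the same label therefore witnesses (D).
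\end{proof}

\subsection{Proof of the marker property}\label{ss:M}

From now on, ``controlled'' and ``shadow'' refer to $\CG'$ and $N'$. We first construct markers at a single level.

\begin{lem}\label{lem:mis}
There is an increasing elementary function $e$, with $e(t)\ge t$, such that the following holds. If $e(k+\ell)\le w_k$ and $D\subseteq W(\ell)\setminus N'$ is symmetric, then there is a Borel set $I$ such that $I\cap D\cdot I=\varnothing$, $I\cup D\cdot I=X$, and the membership of $x$ in $I$ depends only on $p_k^1(x)$.
\end{lem}

\begin{proof}
For $g\in D$, the pair $(\pi_k(x),\pi_k(g\cdot x))$ lies in $T_kW_kT_k^{-1}$ and not in $E_{N'}$. So $c_k\circ\pi_k$ is a proper coloring of the graph $D$. We apply the Cole--Vishkin reduction \cite{CV}. Given a proper $K$-coloring, written in binary, let the new color of $x$ record, for each $g\in D$, the first position at which the colors of $x$ and $g\cdot x$ differ and the digit of the color of $x$ there. The new colors of $x$ and $g\cdot x$ differ in their $g$-entries. So this is a proper coloring with at most $(2\lceil\log_2K\rceil)^{|D|}$ colors.

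If $K$ exceeds a suitable elementary function $K_0$ of $|D|$, two such steps leave at most $\log_2K$ colors. By \eqref{eq:logstar}, at most $2(k+c)$ steps bring the number of colors down to $K_0$. Now build a maximal independent set $I$ greedily, one color at a time. Each step of either kind consults only $D$-neighbors. So the membership of $x$ in $I$ depends only on the values $\pi_k(g\cdot x)$ for $g\in W\big(\ell(2(k+c)+K_0)\big)$. Since $|D|\le3^\ell$, this radius is elementary in $k+\ell$.
\end{proof}

Because $w_k$ is a tower of height $k$, the hypothesis $e(k+\ell)\le w_k$ holds for all large $k$ whenever $\ell$ is an elementary function of $k$. We will also use the following consequence of regularity on $B_k^3(x)$:
\begin{equation}\label{eq:lift}
\text{if $d_k(x)\ge3$, $g,g'\in W_k^2$ and $gN'=g'N'$, then $p_k^1(g\cdot x)=p_k^1(g'\cdot x)$.}
\end{equation}

The next lemma will allow us to choose a level which is locally constant on each of two sets.

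\begin{lem}\label{lem:two}
Let $N'\le H\le\Gamma$ with $H/N'$ finitely generated and abelian, and let $V\subseteq E_H$ be controlled. Then there is a Borel partition $X=U_0\sqcup U_1$ such that all $V$-components of $U_0$ and of $U_1$ are finite.
\end{lem}

\begin{proof}
We may assume that $V$ is symmetric and reflexive. Write $H/N'$ additively, fix a finite generating set $F$, and let $\|h\|$ be the least $\lambda$ with $h\in Q_F(\lambda)$. For a suitable integer $c_0$, each $h$ has a lift $\tilde h\in H\cap W(c_0\|h\|)$. Since $V^2$ is controlled, there is $j$ such that $\delta(\tilde h\cdot x,y)\le j$ whenever $(x,y)\in V^2$ has shadow $h$.

Put $L_k=12^kk!$. Choose $k_0\ge3$ such that for all $k\ge k_0$ we have $e(k+6c_0L_k)\le w_k$, and $\|h\|\le L_k/k$ for every $h\in\sh(V^2)$. Below, $k\ge k_0$. Note that $\tilde h\in W_k$ whenever $\|h\|\le6L_k$.

Let $I_k$ be given by Lemma~\ref{lem:mis} for $D=\{\tilde h^{\pm1}:0<\|h\|\le5L_k\}$. When $d_k(x)\ge3$, put
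\[
\Lambda_k(x)=\{h:\|h\|\le6L_k\text{ and }\tilde h\cdot x\in I_k\}.
\]
By \eqref{eq:lift}, distinct elements of $\Lambda_k(x)$ are more than $5L_k$ apart, and $\Lambda_k(x)$ meets $Q_F(5L_k)$.

A \emph{type} is a vector $\alpha\in\{-4,-2,0,2,4\}^F$. Fix a type for the moment, and put $z_k=L_k\sum_f\alpha_ff$. If $d_k(x)\ge3$, there is at most one $h\in\Lambda_k(x)$ with $\|h-z_k\|\le2L_k$. If it exists, we call it the \emph{marker} of $x$ and put
\[
\psi_k(x)=\pi_k(\tilde h\cdot x),\qquad
u_k(x)=\min\big\{d_k(x)-3,\ k\,(2-\|h-z_k\|/L_k)\big\}.
\]
In all other cases, put $\psi_k(x)=x$ and $u_k(x)=0$.

\begin{claim}
Let $(x,y)\in E_H$ have shadow $h_0$, where $\|h_0\|\le L_k/k$ and $\delta_k(\tilde h_0\cdot x,y)\le i$. If $u_k(x)>i+1$, then $u_k(y)\ge u_k(x)-i-1$ and $\psi_k(y)=\psi_k(x)$.
\end{claim}

To see this, note that $d_k(x)>i+4$. So $d_k(\tilde h_0\cdot x)>i+3$, which gives $p_k^2(y)=p_k^2(\tilde h_0\cdot x)$. Also $d_k(y)\ge d_k(x)-i-1>3$. Let $h$ be the marker of $x$, and let $h_1=h-h_0$. Since $u_k(x)>1$,
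\[
\|h_1-z_k\|\le\|h-z_k\|+L_k/k\le2L_k.
\]
In particular $\|h_1\|\le6L_k$. Using \eqref{eq:lift},
\[
p_k^1(\tilde h_1\cdot y)=p_k^1(\tilde h_1\tilde h_0\cdot x)=p_k^1(\tilde h\cdot x).
\]
Hence $h_1$ is the marker of $y$, and $\psi_k(y)=\psi_k(x)$. In passing from $x$ to $y$, the two terms defining $u_k$ drop by at most $i+1$ and $1$ respectively. This proves the claim.

Let $\vartheta_{k_0-1}$ be the identity, and put $\vartheta_k=\psi_k\vartheta_{k-1}$ and $f_k=u_k\circ\vartheta_{k-1}$. The maps $\vartheta_k$ are finite-to-one. By \eqref{eq:B} and induction, $\vartheta_{k-1}\subseteq B_k\cap E_H$. The shadow of $(x,\vartheta_{k-1}(x))$ has norm at most
\[
6(L_{k_0}+\dots+L_{k-1})\le12L_{k-1}=L_k/k.
\]
By Lemma~\ref{lem:delta}(1), this pair and its reverse satisfy the hypothesis of the claim with $i=2$.

Given $(x,y)\in V^2$, apply the claim three times along $\vartheta_{k-1}(x),x,y,\vartheta_{k-1}(y)$. It shows that if $f_k(x)>j+7$, then $f_k(y)\ge f_k(x)-j-7$ and $\vartheta_k(y)=\vartheta_k(x)$. Since $f_k\ge0$ and $V^2$ is symmetric, $|f_k(x)-f_k(y)|\le j+7$ in all cases. So the Borel set $X_\alpha=\{x:\sup_kf_k(x)=\infty\}$ is $V$-invariant, and Lemma~\ref{lem:nest} applies on it to $V^2$, with constant $j+7$.

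The sets $X_\alpha$ cover $X$. Indeed, suppose $d_k(x)=k$. Some element of $\Lambda_k(x)$ lies in $Q_F(5L_k)$, and hence within $L_k$ of $z_k$ for some type. For that type $u_k(x)=k-3$, and the claim gives $f_k(x)\ge k-6$. This happens for infinitely many $k$, and there are only finitely many types.

Using at each $x$ the first type with $x\in X_\alpha$, we obtain a Borel partition of $X$ into finite classes such that each $V^2(x)$ meets at most two classes. Let $U_0$ be the set of $x$ such that $V(x)$ lies in one class, and let $U_1=X\setminus U_0$. A $V$-component of $U_0$ lies in one class. If $x,y\in U_1$ are $V$-related, then $V(x)\cup V(y)\subseteq V^2(x)$, so $V(x)$ and $V(y)$ meet the same two classes. Hence a $V$-component of $U_1$ lies in the union of two classes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
By Lemma~\ref{lem:D}, it remains to verify (M) for $\CG'$. Let $D$ and $V$ be given. There is $j$ such that $\delta(g\cdot x,y)\le j$ whenever $g\in D$ and $(x,y)\in V$ has shadow $gN'$. For all large $k$, let $I_k$ be given by Lemma~\ref{lem:mis} for $D\setminus N'$. Apply Lemma~\ref{lem:two} to $H=\langle D\rangle N'$ and the relation $DVD$, obtaining $U_0$ and $U_1$.

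Let $Y$ be a $DVD$-component of some $U_i$. The set $D\cdot Y$ is finite and lies in one $\Gamma$-orbit. So $d_k\ge k-1$ on all of it for infinitely many $k$. Let $k(Y)$ be the least $k$ for which $I_k$ is defined and $d_k>j+1$ on $D\cdot Y$. Put
\[
M_i=\bigcup\{(D\cdot Y)\cap I_{k(Y)}:Y\text{ is a $DVD$-component of }U_i\}.
\]
Each $x\in Y$ has a $D$-translate in $I_{k(Y)}$, so $D\cdot(M_0\cup M_1)=X$.

Suppose that $x,y\in M_i$ come from components $Y,Y'$, and that $(x,y)\in V$. Then a point of $Y$ is $DVD$-related to a point of $Y'$, so $Y=Y'$. Put $k=k(Y)$, and let $(x,y)$ have shadow $gN'$ with $g\in D$. Since $\delta_k(g\cdot x,y)\le j$ and $d_k(y)>j+1$, we have $p_k^1(g\cdot x)=p_k^1(y)$. So both $x$ and $g\cdot x$ lie in $I_k$, which forces $g\in N'$. Thus $(x,y)\in E_{N'}$.
\end{proof}

\section{Applications of the Extension Theorem}\label{sec:app}

\subsection{The hyperfiniteness problem}

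\begin{proof}[Proof of the Main Theorem]
Take an ascending normal series of $\Gamma$ with abelian factors. It has countable length. By Lemma~\ref{lem:limit} at the start and at limit stages, and by Theorem~\ref{thm:ext} at successor stages, its terms have an increasing chain of good coarse structures. In particular, $\Gamma$ has one.

Now run the construction of \S\ref{sec:ext} once more, with $N=N'=\Gamma$. A map which is regular on $C_k(x)$ is then constant there. Let $\theta_k=\pi_k\cdots\pi_1$, and let $x\,F_k\,y$ mean $\theta_k(x)=\theta_k(y)$. The $F_k$ are increasing finite Borel subequivalence relations of $E_\Gamma$. Given $y=g\cdot x$, choose $k\ge2$ such that $g\in W_k$ and $\pi_k$ is constant on $C_k(x)$. By \eqref{eq:theta}, both $\theta_{k-1}(x)$ and $\theta_{k-1}(y)$ lie in $B_k^2(x)\subseteq C_k(x)$. So $x\,F_k\,y$, which proves (1). Statement (2) is Lemma~\ref{lem:two} with $H=\Gamma$ and $V=S$.
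\end{proof}

\begin{cor}
Let $\Gamma$ be a countable group with a hyperabelian subgroup of finite index. Every Borel action of $\Gamma$ in which only countably many stabilizers occur is hyperfinite.
\end{cor}

\begin{proof}
We use three closure properties from \cite[\S1]{JKL}. Hyperfiniteness passes to extensions of finite index, from a Borel complete section to the whole relation, and to countable unions of invariant Borel sets. By the first, we may assume that $\Gamma$ is hyperabelian. On the Borel set of points with stabilizer $H$, the orbit relation is generated by a free action of $N_\Gamma(H)/H$, where $N_\Gamma(H)$ is the normalizer. This group is hyperabelian, so the Main Theorem applies. The other two properties finish the proof.
\end{proof}

\subsection{Borel chromatic numbers}

Let $F(2^\Gamma)$ be the free part of the shift action on $2^\Gamma$. The equality $\chi_B(F(2^{\Z^n}))=3$, announced in \cite{GJKS} and proved in \cite{GJKSb}, contrasts with the continuous chromatic number $4$ computed in \cite{GJKS} for $n\ge2$. Its upper bound extends to all finitely generated solvable groups.

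\begin{cor}
Let $\Gamma$ be a hyperabelian group with a finite symmetric generating set $S\not\ni1$, and let $\chi$ be the chromatic number of its Cayley graph. Then the Schreier graph of any free Borel action of $\Gamma$, in particular that on $F(2^\Gamma)$, has a Borel proper coloring with $2\chi-1$ colors.
\end{cor}

\begin{proof}
We use the argument of Conley and Miller \cite{CM}. Take $U_0,U_1$ from the Main Theorem for the set $(S\cup\{1\})^3$. Then $U_0^+=U_0\cup S\cdot U_0$ has finite components, so it has a Borel proper coloring with colors $1,\dots,\chi$. Erase the color $\chi$ from $U_0^+\setminus U_0$. No uncolored point is now adjacent to a point of color $\chi$. The uncolored points lie in $U_1$, so they form finite components and can be colored with $\chi,\dots,2\chi-1$.
\end{proof}

\subsection{Two questions}

Freeness is what makes shadows well defined. Without it, an element outside $N$ may preserve an $N$-orbit while moving its points by amounts which the coarse structure does not bound.

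\begin{ques}
Is every Borel action of a countable solvable group hyperfinite, with no restriction on the stabilizers?
\end{ques}

That the factors are abelian gives the explicit bounds of Lemma~\ref{lem:regions} and of \eqref{eq:logstar}. Our induction also needs every term of the series to be normal in the whole group.

\begin{ques}
Does the Main Theorem hold for all countable elementary amenable groups?
\end{ques}

\end{document}
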